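\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Ee{\mathbb E}\def\Pp{\mathbb P}
\def\I{\mathbf 1}\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cM{\mathcal M}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\title[Brox's diffusion in every dimension]{Anderson localization and annealed heat kernel asymptotics for Brox's diffusion in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brox's diffusion in $\R^d$ is the symmetric diffusion whose potential is L\'evy's Brownian motion or, more generally, a fractional Brownian field of index $H\in(0,1)$. For all $d$ and $H$, we describe the part of its spectrum that governs the heat kernel at large times. Almost surely the generator has dense pure point spectrum on a non-random interval $[0,\lambda_0]$, and an eigenfunction with eigenvalue $\lambda$ decays exponentially at a rate at least of order $|\log\lambda|^{1-1/H}$. The annealed on-diagonal heat kernel is asymptotic to $\theta(\log t)^{-d/H}$, where $\theta$ is the mean number of valleys of depth at least one per unit volume. The main tools are a renormalization argument for a weighted extremal length and a Wegner estimate based on a logarithmic test function.

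\medskip
\noindent\textbf{Keywords:} Brox's diffusion; heat kernel; Anderson localization; density of states; extremal length

\medskip
\noindent\textbf{MSC 2020:} 60K37; 60J60; 35K08; 47B80; 82B44.
\end{abstract}

\section{Introduction and main results}
\subsection{Background}
Let $d\ge1$ and $H\in(0,1)$, and let $W$ be the continuous centered Gaussian field on $\R^d$ with
$$W(0)=0,\qquad \Ee\big[(W(x)-W(y))^2\big]=|x-y|^{2H}.$$
For $H=1/2$ this is L\'evy's Brownian motion with a $d$-dimensional parameter. Brox's diffusion is the formal solution of
$$dX(t)=-\tfrac12\nabla W(X(t))\,dt+dB(t),$$
where $B$ is a Brownian motion independent of $W$. For fixed $W$, it is defined by the closure in $L^2(e^{-W}dx)$ of the form $\frac12\int|\nabla f|^2e^{-W}dx$ on $C_c^\infty(\R^d)$. Its generator is
$$L=\tfrac12e^{W}\nabla\cdot\big(e^{-W}\nabla\big).$$
It has a continuous heat kernel $p^X(t,x,y)$ with respect to $e^{-W}dx$, and $p(t,x,y)=p^X(t,x,y)e^{-W(y)}$ is its transition density with respect to Lebesgue measure.

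The case $d=1$, $H=1/2$ is Brox's continuous version \cite{Br} of Sinai's walk \cite{Si}. For this case Chen and Wang \cite{CW} proved that, for every $\eps>0$ and large $t$,
\begin{equation}\label{e:CW}
\frac{c}{(\log t)^2(\log\log t)^{11}}\le\Ee[p(t,x,x)]\le\frac{C(\log\log t)^{5+\eps}}{(\log t)^2}.
\end{equation}
Devulder \cite{De} proved an annealed local limit theorem for Sinai's walk, and Bovier and Faggionato \cite{BF} described the small eigenvalues of that walk in a finite interval. In the physics literature, Bouchaud, Comtet, Georges and Le Doussal \cite{BCGL} computed the density of states and the Lyapunov exponent of $L$. All these works rely on explicit one-dimensional formulas.

Much less is known for $d\ge2$. Durrett \cite{Du} showed that lattice walks in such potentials are recurrent and move on a logarithmic scale. Recurrence of $X$ is due to Tanaka \cite{Ta} for $H=1/2$; see \cite{KTT} for other Gaussian fields. Mathieu \cite{M1,M2} studied $X$ on the scale $(\log t)^{1/H}$ through the zero noise limit. Recently Shiozawa and Wang \cite{SW} proved that the essential spectrum of $-L$ starts at $0$. These results leave open the rate at which the heat kernel decays and the nature of the spectrum responsible for that decay.

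\subsection{Main results}
We answer both questions. The first result is quenched.

\begin{theorem}\label{t:loc}
For all $d\ge1$ and $H\in(0,1)$ there are non-random constants $\lambda_0\in(0,1)$ and $c_0>0$ such that the following statements hold almost surely.
\begin{itemize}
\item[(i)] The spectrum of $-L$ is $[0,\infty)$, and it is pure point in $[0,\lambda_0]$. Zero is not an eigenvalue.
\item[(ii)] Every eigenfunction $f$ of $-L$ with eigenvalue $\lambda\in(0,\lambda_0]$ satisfies
$$\limsup_{|x|\to\infty}\frac{\log|f(x)|}{|x|}\le-c_0|\log\lambda|^{1-1/H}.$$
\end{itemize}
\end{theorem}

Thus, up to an exponentially small error, the heat kernel is a sum of exponentially localized modes.

\begin{corollary}\label{c:exp}
Almost surely there are orthonormal eigenfunctions $f_i$, with eigenvalues $\lambda_i$ dense in $[0,\lambda_0]$, such that for all $x,y\in\R^d$ and $t\ge1$,
$$\Big|p^X(t,x,y)-\sum_ie^{-\lambda_it}f_i(x)f_i(y)\Big|\le e^{-\lambda_0(t-1)}\sqrt{p^X(1,x,x)\,p^X(1,y,y)}.$$
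\end{corollary}

The second result is annealed. Define the \emph{depth} of a point $m\in\R^d$ by
$$\mathsf D(m)=\inf\Big\{\max_\gamma W-W(m):\ \gamma\text{ is a curve from $m$ to a point $y$ with }W(y)<W(m)\Big\},$$
with $\inf\emptyset=\infty$. Points of positive depth are local minima. Set
$$\theta=\Ee\,\#\{m\in[0,1]^d:\mathsf D(m)\ge1\},\qquad
\mathcal N(\lambda)=\Ee\operatorname{Tr}\big(\I_{[0,1]^d}\I_{[0,\lambda]}(-L)\I_{[0,1]^d}\big).$$
The function $\mathcal N$ is the integrated density of states.

\begin{theorem}\label{t:ann}
For all $d\ge1$ and $H\in(0,1)$ we have $0<\theta<\infty$, and for every $x\in\R^d$,
$$\lim_{t\to\infty}(\log t)^{d/H}\,\Ee[p(t,x,x)]=\theta=\lim_{\lambda\downarrow0}|\log\lambda|^{d/H}\mathcal N(\lambda).$$
\end{theorem}

\begin{remark}\rm
\begin{itemize}
\item[(i)] For $d=1$ and $H=1/2$, the renewal theorem of Neveu and Pitman \cite{NP} gives $\theta=1/2$. Hence $\Ee[p(t,x,x)]\sim1/(2\log^2t)$, which removes the corrections in \eqref{e:CW} and agrees with \cite{BCGL,De}. In L\'evy's Brownian potential on $\R^d$ the order is $(\log t)^{-2d}$.
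\item[(ii)] For $H=1/2$ the rate in Theorem \ref{t:loc}(ii) is $1/|\log\lambda|$, which is the order of the one-dimensional Lyapunov exponent found in \cite{BCGL}.
\item[(iii)] Localization for Schr\"odinger operators with Gaussian potentials \cite{FLM}, and for divergence form operators near the edges of a gap \cite{FK}, starts from a very small density of states. Here $\mathcal N$ vanishes only logarithmically, so that mechanism is not available. We know of no earlier result on the spectral type of $L$ for $d\ge2$.
\item[(iv)] We do not determine the spectral type above $\lambda_0$, and we do not prove a matching lower bound on the eigenfunctions.
\end{itemize}
\end{remark}

\subsection{Approach}
After rescaling, the potential becomes $\beta W$ with $\beta$ large, and the relevant energies are exponentially small in $\beta$. At such an energy $E$, the usual Combes--Thomas rate $\sqrt E$ is useless. We need a decay rate of order $\beta$ for the resolvent.

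We measure this decay by a weighted extremal length $\Gamma$. Its definition is an inequality of cutoff Sobolev type (see \cite{AB}), and its use is in the spirit of Agmon \cite{Ag}. The key step is a comparison of two scales. A box is $n$ sub-boxes wide, while its valleys are only $n^H$ times deeper than theirs. Since $H<1$, this leaves room to pass from the energy of the sub-boxes to the much lower energy of the box. We then move from negative to positive energies by using the classical relation between small eigenvalues and depths of valleys \cite{HKS,Mi}, which we prove in the form needed.

The eigenvalues are not monotone in $W$. Following an idea of Erd\H{o}s and Hasler \cite{EH} for random magnetic fields, we obtain a Wegner estimate from the squares of their derivatives. The required lower bound on these derivatives comes from a logarithmic test function. We conclude by a multiscale analysis in the tradition of \cite{FS,DK,GK}. To deal with the long range correlations of $W$, we condition on its coarse part and keep all estimates uniform in that part.

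Section \ref{s:pre} collects preliminary estimates and Section \ref{s:res} proves the resolvent bound. Theorems \ref{t:loc} and \ref{t:ann} are proved in Sections \ref{s:loc} and \ref{s:ann}. Section \ref{s:ann} depends only on Section \ref{s:pre}.

Throughout, $Q_r(z)=\{x:|x-z|_\infty\le r\}$ and $Q_r=Q_r(0)$. Distances and diameters in $\R^d$ refer to $|\cdot|_\infty$. We put $\alpha=H/2$ and write $[\Phi]_D$ for the $\alpha$-H\"older seminorm of $\Phi$ on $D$. The constants $c,C$ may change from line to line, and depend only on $d$ and $H$ unless stated otherwise.

\section{Preliminary estimates}\label{s:pre}
\subsection{The environment}
The field $\beta^{-1}W(\beta^{1/H}\cdot)$ has the law of $W$. Measuring length in units of $\beta^{1/H}$ therefore replaces the potential by $\beta W$ in law. Times are then divided, and eigenvalues multiplied, by $\beta^{2/H}$. Additive constants in the potential play no role.

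Take a smooth radial function $\chi_0\ge0$ supported in $\{|x|\le1/2\}$, and a white noise $\mathcal W$ on $\R^d\times(0,\infty)$. For $0\le a<b<\infty$ put
$$W_{a,b}(x)=\int_{\R^d\times(a,b]}\chi_0\Big(\frac{x-y}u\Big)u^{H-(d+1)/2}\,\mathcal W(dy,du).$$
Define $W_{a,\infty}$ in the same way, after subtracting $\chi_0(-y/u)$ from $\chi_0((x-y)/u)$. For a suitable normalization of $\chi_0$, the field $W_{0,\infty}$ has the law of $W$. So we may write $W=W_{0,b}+W_{b,\infty}$ up to an additive constant. Fields with disjoint index intervals are independent. The field $W_{0,b}$ is stationary, its restrictions to sets at distance at least $b$ are independent, and $b^{-H}W_{0,b}(b\,\cdot)$ has the law of
$$U:=W_{0,1}.$$
For $a>0$ the field $W_{a,b}$ is smooth. Scaling and Fernique's theorem give, uniformly in $z$ and $b$,
\begin{equation}\label{e:grad}
\Pp\Big(\sup_{Q_a(z)}|\nabla W_{a,b}|>y\,a^{H-1}\Big)\le Ce^{-cy^2},\qquad \Ee\big([W_{0,b}]_{Q_r(z)}\big)\le Cr^{H-\alpha}.
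\end{equation}
Also, $[W]_{Q_r}$ has moments of all orders.

The spectral density of $U$ is a multiple of $\int_0^1u^{d+2H-1}|\hat\chi_0(u\omega)|^2du\ge c(1+|\omega|)^{-d-2H}$. Hence every $\phi\in C_c^\infty(\R^d)$ belongs to the Cameron--Martin space of $U$, with norm $|\phi|_{U}\le C\sum_{j\le d+1}\|\nabla^j\phi\|_{L^2}$. For linearly independent $\phi_1,\dots,\phi_J\in C_c^\infty(\R^d)$ we can thus write
\begin{equation}\label{e:bump}
U=U'+\sum_{i=1}^J\xi_i\phi_i,
\end{equation}
where $(\xi_i)$ is a Gaussian vector independent of $U'$, with density bounded by $\prod_i|\phi_i|_U$.

The following lemma says that long shallow valleys are rare.

\begin{lemma}\label{l:shallow}
Let $V=U+h$, where $h$ is continuous and independent of $U$. Let $m\in\R^d$, $r,\kappa>0$ and $J\ge1$, and let $b$ be a measurable function of $V(m)$. The probability that the component of $m$ in $Q_r(m)\cap\{V<b\}$ meets $\partial Q_r(m)$ but not $\{V<b-\kappa\}$ is at most $C(r,J)\kappa^J$.
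\end{lemma}
\begin{proof}
Put $D_i=Q_{ir/J}(m)$. Use \eqref{e:bump} with functions $\phi_i\ge0$ equal to $1$ on $\partial D_i$ and to $0$ on $D_{i-1}$. Condition on $U'$ and $h$, which determine $b$. Let $F_i$ be the event that the component of $m$ in $D_i\cap\{V<b\}$ meets $\partial D_i$ but not $\{V<b-\kappa\}$. It depends only on $\xi_1,\dots,\xi_i$, and the event in the lemma implies all the $F_i$.

If $F_i$ holds, decreasing $\xi_i$ by more than $\kappa$ enlarges the component and pushes one of its points on $\partial D_i$ below $b-\kappa$. So, given $\xi_1,\dots,\xi_{i-1}$, the values of $\xi_i$ for which $F_i$ holds lie in an interval of length $\kappa$. By Fubini's theorem, $\bigcap_iF_i$ has Lebesgue measure at most $\kappa^J$.
\end{proof}

\subsection{Local estimates}
For a continuous potential $\Phi$, write $\mu=e^{-\Phi}dx$ and $\|f\|_F^2=\int_F|f|^2d\mu$. For a cube $D$, let $\cF_D$ be the Sobolev space of functions with square integrable gradient on $D$. Let $\cA_D$ be the Neumann operator in $L^2(D,\mu)$ with form $\|\nabla f\|_D^2$ and form domain $\cF_D$. We write $\cA=-e^\Phi\nabla\cdot(e^{-\Phi}\nabla)$ for the operator on $\R^d$, so that $\cA=-2L$ when $\Phi=W$. The semigroup $S_t=e^{-t\cA/2}$ has kernel $q_t(x,y)$ with respect to $\mu$.

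A \emph{solution at energy $E$} in $D$ is a function $f\in\cF_D$ satisfying $\cA f=Ef$ weakly in the interior of $D$. If $0\le E\le1$ and $\chi$ is Lipschitz with support in that interior, testing with $\chi^2f$ gives Caccioppoli's inequality
\begin{equation}\label{e:cac}
\|\chi\nabla f\|_D^2\le2\|\chi f\|_D^2+4\|f\nabla\chi\|_D^2.
\end{equation}

Suppose that $D$ has radius $r\ge1$ and $[\Phi]_D\le N$, where $N\ge1$. \emph{The letter $P$ denotes a quantity of the form $C(Nr)^C$, which may change from line to line.} Partition $D$ into congruent cubes, called cells, of side $\eta\asymp N^{-1/\alpha}$. We take the implicit constant small, so that in particular $\Phi$ oscillates by at most $1$ on sets of diameter $10\eta$. Let $\bar f$ be the function equal on each cell to the Lebesgue average of $f$ over that cell.

\begin{lemma}\label{l:cell}
For $f\in\cF_D$ the following hold.
\begin{itemize}
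\item[(a)] $\|f-\bar f\|_D\le\frac12\|\nabla f\|_D$. Consequently $\cA_D$ has at most $P$ eigenvalues in $[0,2]$.
\item[(b)] $|\bar f(x)|\le Pe^{\Phi(x)/2}\|f\|_D$.
\item[(c)] If a curve in $D\cap\{\Phi\le b\}$ joins $x$ to $y$, then $|\bar f(x)-\bar f(y)|\le Pe^{b/2}\|\nabla f\|_D$.
\end{itemize}
\end{lemma}
\begin{proof}
The inequality in (a) is the Poincar\'e inequality on each cell, and the eigenvalue count follows by min-max. Part (b) is the Cauchy--Schwarz inequality. For (c), the curve yields a chain of at most $P$ cells on which $\Phi\le b+1$. Apply the Poincar\'e inequality on a cube of side $2\eta$ containing two consecutive cells, and sum.
\end{proof}

On the scale $\eta$ the operator is uniformly elliptic, with uniformly H\"older coefficients. We use three standard consequences, valid when $Q_{3\eta}(x)\subset D$. First, if $\cA f=g$ in $Q_{3\eta}(x)$ and $a\in\R$, then \cite[Theorem 8.17]{GT}
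\begin{equation}\label{e:moser}
\sup_{Q_\eta(x)}|f-a|\le Pe^{\Phi(x)/2}\|f-a\|_{Q_{3\eta}(x)}+C\sup_{Q_{3\eta}(x)}|g|.
\end{equation}
Second, a solution at energy $E\in[0,2]$ satisfies \cite[Theorem 8.32 and Corollary 8.36]{GT}
\begin{equation}\label{e:schauder}
\|f\|_{C^{1,\alpha}(Q_\eta(x))}\le Pe^{\Phi(x)/2}\|f\|_{Q_{3\eta}(x)}.
\end{equation}
For eigenfunctions of $\cA_D$ this holds up to the boundary, by even reflection. Third, the local parabolic Harnack inequality \cite{St} and $\int q_t(x,y)\mu(dy)\le1$ give
\begin{equation}\label{e:diag}
q_1(x,x)\le Pe^{\Phi(x)}.
\end{equation}

\section{Resolvent estimates at exponentially small energies}\label{s:res}
The aim of this section is the following statement.

\begin{proposition}\label{p:init}
For all $\delta>0$ and $M,K\ge1$ there are $\kappa\in(0,1/2)$ and $\beta_0$ with the following property. Let $\beta\ge\beta_0$, let $h$ be $M$-Lipschitz on $Q_3$, and let $\Phi=\beta(U+h)$. Then, with probability at least $1-\delta$, every $E\in[e^{-\kappa\beta}/2,e^{-\kappa\beta}]$ lies outside $\sigma(\cA_{Q_3})$ and satisfies
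$$\big\|\I_{Q_3\setminus Q_2}(\cA_{Q_3}-E)^{-1}\I_{Q_1}\big\|\le e^{-K\kappa\beta}.$$
\end{proposition}

\subsection{A weighted extremal length}
For $\lambda>0$, let $\Gamma(\Phi,\lambda)$ be the supremum of the numbers $\Gamma$ with the following property. For every smooth $f>0$ on $Q_3$ there is a bounded Borel function $\rho\ge0$ on $Q_2$ such that
\begin{equation}\label{e:Gamma}
\int_{Q_2}\rho^2f^2\,d\mu\le\int_{Q_3}\big(|\nabla f|^2+\lambda f^2\big)\,d\mu
\qquad\text{and}\qquad\int_\gamma\rho\,ds\ge\Gamma
\end{equation}
for all rectifiable curves $\gamma\subset Q_2$ of diameter at least $1$.

This quantity is nondecreasing in $\lambda$, and a constant $\rho$ shows that $\Gamma(\Phi,\lambda)\ge\sqrt\lambda$. It is continuous in $\Phi$ for the uniform norm, hence measurable. If $\Gamma<\Gamma(\Phi,\lambda)$, a function $\rho$ as in \eqref{e:Gamma} exists for every continuous $f\ge0$ in $\cF_{Q_3}$. Indeed, such an $f$ can be approximated from above, in $\cF_{Q_3}$, by smooth positive functions.

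\begin{lemma}\label{l:flux}
For all $\lambda>0$,
$$\big\|\I_{Q_3\setminus Q_2}(\cA_{Q_3}+\lambda)^{-1}\I_{Q_1}\big\|\le\lambda^{-1}e^{1-\Gamma(\Phi,\lambda)}.$$
\end{lemma}
\begin{proof}
All integrals are over $Q_3$ with respect to $\mu$. Let $a,b\ge0$ be bounded functions of norm $1$, vanishing outside $Q_1$ and on $Q_2$ respectively. Put $u=(\cA_{Q_3}+\lambda)^{-1}b$ and $v=(\cA_{Q_3}+\lambda)^{-1}a$. By reflection and the De Giorgi--Moser theory, $u$ and $v$ are continuous and strictly positive on $Q_3$. Since the resolvent preserves positivity, it suffices to bound
$$J:=\int au=\int bv=\int(\nabla u\cdot\nabla v+\lambda uv).$$
Set $f=\sqrt{uv}$, $\phi=\frac12\log(u/v)$ and $I=\int f^2|\nabla\phi|^2$. Since $\nabla u\cdot\nabla v=|\nabla f|^2-f^2|\nabla\phi|^2$, we have
$$\int(|\nabla f|^2+\lambda f^2)=J+I.$$
For bounded $\psi\in\cF_{Q_3}$, test the equation of $u$ with $\psi v$ and that of $v$ with $\psi u$, and subtract. This gives
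\begin{equation}\label{e:flux}
\int\psi\,(bv-au)=2\int f^2\,\nabla\phi\cdot\nabla\psi.
\end{equation}

Let $\Gamma<\Gamma(\Phi,\lambda)$, take $\rho$ for this $f$, and extend it by zero. Let $\psi$ be the minimum of $\Gamma$ and the $\rho$-distance to $Q_1$. Then $\psi$ is Lipschitz, $|\nabla\psi|\le\rho$ almost everywhere, $\psi=0$ on $Q_1$, and $\psi=\Gamma$ outside $Q_2$. Hence \eqref{e:flux} gives
$$\Gamma J\le2\sqrt{I(J+I)}\le J+2I.$$
Next take $\psi=\phi$ in \eqref{e:flux}. By Jensen's inequality,
$$2I=\frac12\int bv\log\frac uv+\frac12\int au\log\frac vu\le\frac J2\log\frac{\int bu}J+\frac J2\log\frac{\int av}J\le J\log\frac1{\lambda J}.$$
Therefore $\Gamma\le1-\log(\lambda J)$, as required.
\end{proof}

\subsection{Lower bound for the extremal length}
\begin{proposition}\label{p:Gamma}
For all $\delta>0$ and $M\ge1$ there are $\kappa_0,c_*>0$ such that, for every $\beta\ge1$ and every $M$-Lipschitz function $h$ on $Q_3$,
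$$\Pp\big(\Gamma(\beta(U+h),e^{-\kappa_0\beta})\le c_*\beta\big)\le\delta.$$
\end{proposition}

We first prove a deterministic comparison of two scales. Fix $r_0=1/100$. For a continuous function $V$ on $Q_3$ and $m\in Q_{5/2}$, define the escape level
$$e(m)=\inf\Big\{\max_\gamma V:\ \gamma\subset Q_{r_0}(m)\text{ joins $m$ to }\partial Q_{r_0}(m)\Big\}.$$

\begin{lemma}\label{l:step}
Let $n\ge1000$ be an integer, $M_1\ge1$, $\kappa\in(0,1)$, $\kappa'=\kappa n^{-H}$ and $0<s\le\kappa'/20$. Let $\cM\subset Q_{5/2}$ be finite and let $\Gamma'>0$. Assume the following.
\begin{itemize}
\item[(A1)] $[V]_{Q_3}\le M_1$. Each $x\in Q_{9/4}$ is within distance $r_0$ of some $m\in\cM$ such that $V\le V(x)+\kappa'/4$ on the segment $[x,m]$.
\item[(A2)] If $m\in\cM$, $b\in s\Z$ and $e(m)<b$, then the component of $m$ in $Q_{r_0}(m)\cap\{V<b\}$ meets $\{V<b-\kappa\}$.
\item[(A3)] If $m,m'\in\cM$ and $|m-m'|_\infty\ge3r_0$, then $|e(m)-e(m')|\ge7s$.
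\item[(A4)] The set $\mathcal B$ of those $z\in n^{-1}\Z^d\cap Q_2$ with $\Gamma(\beta V(z+\cdot/n),e^{-\kappa'\beta})\le\Gamma'$ has diameter at most $r_0$.
\end{itemize}
Then there is $c_1>0$, depending only on $d$, such that for $\beta\ge\beta_1(n,M_1,\kappa,s)$,
$$\Gamma(\beta V,e^{-\kappa\beta})\ge c_1\min\{n\Gamma',s\beta\}.$$
\end{lemma}
\begin{proof}
We use Lemma \ref{l:cell} with $\Phi=\beta V$, $D=Q_3$ and $N=\beta M_1$, so that $P$ and $1/\eta$ are polynomial in $\beta$. Let $f>0$ be smooth, normalized by
$$\|\nabla f\|_{Q_3}^2+e^{-\kappa\beta}\|f\|_{Q_3}^2=1.$$
Put $g=(2/\beta)\log f$, so that $f^2d\mu=e^{\beta(g-V)}dx$. One may think of $g$ as a water level above the landscape $V$. We split $f$ according to this level, and show that each piece has essentially one deep lake.

\emph{Step 1: the splitting.} For $b\in s\Z$, let $\zeta_b$ equal $1$ on $[b+2s,b+4s]$, vanish outside $(b+s,b+5s)$, and be linear on the two remaining intervals. Let $O_b$ be the union of the components of $\{V<b+7s\}$ which contain a point $m\in\cM$ with $e(m)\ge b+7s$. Each of them lies in the interior of the corresponding cube $Q_{r_0}(m)$. Set
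$$\chi_b=\min\{1,\dist(\cdot,O_b)/\eta\},\qquad f_b=f\,\zeta_b(g)\,\chi_b,$$
with $\chi_b=1$ if $O_b$ is empty. Only finitely many $f_b$ are nonzero. Since $V=b+7s$ on $\partial O_b$, for large $\beta$ we have
\begin{equation}\label{e:rim}
V(x)\ge b+6s\quad\text{whenever }x\notin O_b\text{ and }\chi_b(x)<1.
\end{equation}
Hence $f^2\zeta_b(g)^2e^{-\beta V}\le e^{-s\beta}$ almost everywhere on $\{\nabla\chi_b\ne0\}$. Moreover, $|\nabla(f\zeta_b(g))|\le2|\nabla f|$ once $s\beta\ge2$, and each point contributes to at most five values of $b$. Therefore, for large $\beta$,
\begin{equation}\label{e:energy}
\sum_b\|\nabla f_b\|_{Q_3}^2\le40+Pe^{-s\beta}\le41.
\end{equation}

\emph{Step 2: the mass of the pieces.} Let $Z_b$ be the union of the cubes $Q_{r_0}(m)$ over those $m\in\cM$ with $b\le e(m)<b+7s$. By (A3), its diameter is at most $5r_0$. We claim that
\begin{equation}\label{e:mass}
\sum_b\|f_b\|^2_{Q_{9/4}\setminus Z_b}\le Ce^{3\kappa'\beta/4}.
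\end{equation}
Let $x\in Q_{9/4}\setminus Z_b$ satisfy $f_b(x)\ne0$. If $V(x)\ge b-\kappa'/2$, then
$$f_b(x)^2e^{-\beta V(x)}\le e^{\beta(5s+\kappa'/2)}\le e^{3\kappa'\beta/4}.$$
Otherwise take $m$ from (A1); it is joined to $x$ within $\{V<b\}$. We cannot have $e(m)\ge b+7s$, since then $x\in O_b$ and $f_b(x)=0$. As $x\notin Z_b$, it follows that $e(m)<b$. By (A2), a curve in $\{V<b\}$ joins $x$ to a point $y$ with $V(y)<b-\kappa$. Lemma \ref{l:cell}(b),(c) now give
$$\bar f(x)\le Pe^{\beta(V(y)+\kappa)/2}+Pe^{\beta b/2}\le\tfrac12e^{\beta(b+s)/2}\le\tfrac12f(x).$$
Thus $f_b(x)\le2|f(x)-\bar f(x)|$. By Lemma \ref{l:cell}(a), such points contribute at most a constant to the left side of \eqref{e:mass}. This proves the claim.

\emph{Step 3: the metric.} Consider the pairs $(b,z)$ with $f_b\not\equiv0$, $z\in(n^{-1}\Z^d\cap Q_2)\setminus\mathcal B$ and $Q_{3/n}(z)\cap Z_b=\emptyset$. By (A4) and scaling, there is a function $\rho_{b,z}$ on $Q_{2/n}(z)$ which gives length at least $\Gamma'$ to every curve in that cube of diameter at least $1/n$, and which satisfies
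$$\int\rho_{b,z}^2f_b^2\,d\mu\le\int_{Q_{3/n}(z)}\big(|\nabla f_b|^2+n^2e^{-\kappa'\beta}f_b^2\big)\,d\mu.$$
Extend it by zero, and define on $Q_2$
$$\rho^2=|\nabla\log f|^2+(\beta/\eta)^2\,\I_{\{V>g+s\}}+\sum_{b,z}\rho_{b,z}^2\,\I_{\{f_b=f\}}.$$
The first term contributes at most $1$ to $\int\rho^2f^2d\mu$, and the second at most $Pe^{-s\beta}$. By \eqref{e:energy} and \eqref{e:mass}, the third contributes at most $7^d(41+Cn^2e^{-\kappa'\beta/4})$. So, for large $\beta$, the integral $\int\rho^2f^2d\mu$ is bounded by a constant depending only on $d$.

\emph{Step 4: the length of a curve.} Let $\gamma\subset Q_2$ have diameter at least $1$. If $\osc_\gamma g\ge s$, the first term of $\rho^2$ gives $\gamma$ length at least $s\beta/2$. Otherwise $g(\gamma)\subset[b+2s,b+4s]$ for some $b\in s\Z$. If $V\ge b+6s$ at some point of $\gamma$, then $V>g+s$ on the part of $\gamma$ within distance $\eta$ of that point, and the second term gives length at least $\beta$.

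It remains to treat the case $V<b+6s$ on $\gamma$. Then $\gamma$ does not meet $O_b$, since otherwise it would lie in one component of $O_b$. By \eqref{e:rim}, $f_b=f$ on $\gamma$. The projection of $\gamma$ on some coordinate axis contains an interval of length $1$. Divide this into $n$ equal intervals, and discard those within distance $5/n$ of the projections of $\mathcal B$ or $Z_b$. At least $n/2$ intervals remain. Above each of them $\gamma$ has a subcurve of diameter $1/n$, and these subcurves can be chosen without overlap. Each lies in $Q_{2/n}(z)$ for one of the pairs $(b,z)$ of Step 3. So $\gamma$ has length at least $n\Gamma'/2$.

Dividing $\rho$ by a constant depending only on $d$ gives \eqref{e:Gamma}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Gamma}]
Fix $n\ge1000$ with $c_1n\ge2n^H$ and $n^{1-H}\ge2$. We may decrease $\delta$ so that $(5n)^{2d}\delta\le1/4$. We may also increase $M$ so that, except with probability $\delta/4$, the field $W_{1/n,1}$ is $M$-Lipschitz on $Q_3$. Let $V=U+h$, and choose $M_1$ such that $\Pp([V]_{Q_3}>M_1)\le\delta/4$ for all $M$-Lipschitz $h$.

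For small $\kappa$, put
$$\cM=\kappa^{2/\alpha}\Z^d\cap Q_{5/2},\qquad q=2d/\alpha,\qquad s=\kappa^{2q+1}.$$
Then $\#\cM\le C\kappa^{-q}$, and $[V]_{Q_3}\le M_1$ implies (A1). In (A2), only the levels $b\in(V(m),V(m)+\kappa]$ need checking. There are at most $2\kappa/s$ of them, and each is a function of $V(m)$. By Lemma \ref{l:shallow} with $J\ge3q+1$, condition (A2) fails with probability at most $C\kappa$. For (A3), use \eqref{e:bump} with one function equal to $1$ on $Q_{r_0}(m)$ and supported in the interior of $Q_{2r_0}(m)$. Then $e(m)-e(m')$ equals $\xi_1$ plus a function of $U'$. So (A3) fails with probability at most $C\kappa^{-2q}s=C\kappa$. Fix $\kappa=\kappa_0$ so small that the sum of these two probabilities is at most $\delta/4$.

Let $G(\beta)$ be the supremum of the numbers $\Gamma$ such that
$$\Pp\big(\Gamma(\beta(U+h),e^{-\kappa\beta})\le\Gamma\big)\le\delta\quad\text{for all $M$-Lipschitz $h$}.$$
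Then $G(\beta)\ge e^{-\kappa\beta/2}$. Put $\beta'=\beta n^{-H}$ and $\Gamma'=G(\beta')/2$. We have $\kappa'\beta=\kappa\beta'$ and $\beta V(z+\cdot/n)=\beta'(U_z+h_z)$, where
$$U_z=n^HW_{0,1/n}(z+\cdot/n),\qquad h_z=n^H(W_{1/n,1}+h)(z+\cdot/n).$$
Condition on a realization of $W_{1/n,1}$ that is $M$-Lipschitz on $Q_3$. Then $h_z$ has Lipschitz constant at most $2Mn^{H-1}\le M$, and $U_z$ has the law of $U$. So each $z$ belongs to $\mathcal B$ with probability at most $\delta$. These events are independent for two points at distance larger than $r_0$. Hence (A4) fails with conditional probability at most $(5n)^{2d}\delta^2\le\delta/4$.

Altogether (A1)--(A4) hold with probability at least $1-\delta$. By Lemma \ref{l:step},
$$G(\beta)/\beta\ge\min\{G(\beta')/\beta',\,c_1s\}\qquad\text{for }\beta\ge\beta_1,$$
where we may assume $\beta_1\ge n^H$. Since $G(\beta)/\beta$ is bounded below on $[1,\beta_1]$, iteration gives $\inf_{\beta\ge1}G(\beta)/\beta>0$.
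\end{proof}

\subsection{Positive energies}
\begin{lemma}\label{l:gap}
Let $\kappa,\delta>0$ and $M\ge1$. For all large $\beta$ and all $M$-Lipschitz $h$, the operator $\cA_{Q_3}$ with $\Phi=\beta(U+h)$ has no eigenvalue in $[e^{-\kappa\beta}/4,2e^{-\kappa\beta}]$, with probability at least $1-\delta$.
\end{lemma}
\begin{proof}
Let $V=U+h$, and choose $M_1$ with $\Pp([V]_{Q_3}>M_1)\le\delta/2$ for all such $h$. Divide $Q_3$ into congruent closed cubes $B$, and let $B^*$ be the concentric cube three times as large. We take them so small that $\osc_{B^*\cap Q_3}V\le\kappa/10$ whenever $[V]_{Q_3}\le M_1$. Assume this bound, let $0<s<\kappa/100$, and let $\beta$ be large.

Suppose that $f$ is a normalized eigenfunction with eigenvalue $\lambda$ in the given interval. By Lemma \ref{l:cell}(a), after a change of sign there is a point $x$ with $\bar f(x)\ge ce^{\beta v/2}$, where $v=V(x)$. Let $O$ and $O'$ be the components of $x$ in $Q_3\cap\{V<v+\kappa-s\}$ and in $Q_3\cap\{V<v+\kappa+s\}$. By Lemma \ref{l:cell}(c), $\bar f\ge ce^{\beta v/2}$ on $O$, with a smaller $c$. By Lemma \ref{l:cell}(b), $V\ge v-s$ on $O$.

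We claim that $O'\setminus O$ contains a point $y$ with $V(y)<v+s$. Suppose not, and let $\chi=\min\{1,\dist(\cdot,Q_3\setminus O')/\eta\}$. Testing the eigenvalue equation with $\chi$ gives
$$\Big|\int f\chi\,d\mu\Big|\le\lambda^{-1/2}\|\nabla\chi\|_{Q_3}\le Pe^{-\beta(v+s)/2}.$$
On the other hand, the cell of $x$ gives $\int_O\bar f\chi\,d\mu\ge P^{-1}e^{-\beta v/2}$, while
$$\int_O|f-\bar f|\,d\mu\le C\sqrt\lambda\,e^{-\beta(v-s)/2},\qquad\int_{O'\setminus O}|f|\,d\mu\le Ce^{-\beta(v+s)/2}.$$
These bounds are contradictory for large $\beta$, which proves the claim.

Take cubes $B\ni x$ and $B'\ni y$. Then $B^*\cap Q_3\subset O$ and $B'\cap O=\emptyset$. Let $e(B,B')$ be the infimum of $\max_\gamma V$ over curves in $Q_3$ from $B'$ to $B^*$ that avoid the interior of $B^*$. We have shown that $|e(B,B')-v-\kappa|\le s$ and $v-s\le\min_BV\le v$. Hence
$$\big|e(B,B')-\min\nolimits_BV-\kappa\big|\le2s.$$
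For a fixed pair with $B'\cap B^*=\emptyset$, use \eqref{e:bump} with a function equal to $1$ on $B$ and supported in the interior of $B^*$. It shifts $\min_BV$ and does not affect $e(B,B')$. So the probability that the last inequality holds for some pair is at most $C(\kappa,M_1)s$. Choose $s$ to make this at most $\delta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:init}]
Take $\kappa_0$ and $c_*$ from Proposition \ref{p:Gamma} with $\delta/2$. Let $\kappa\le\kappa_0$ and $E_0=e^{-\kappa\beta}$. For large $\beta$, with probability at least $1-\delta$ we have both $\Gamma(\Phi,E_0)\ge c_*\beta$ and $\sigma(\cA_{Q_3})\cap[E_0/4,2E_0]=\emptyset$.

Fix a bounded domain $\mathcal O\subset\mathbb C$ containing $[-2,-1]\cup[1/2,1]$, at distance at least $1/8$ from $[0,1/4]\cup[2,\infty)$. For unit vectors $a$ and $b$ vanishing outside $Q_1$ and on $Q_2$ respectively, the function
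$$\tau\mapsto E_0\big\langle b,(\cA_{Q_3}-E_0\tau)^{-1}a\big\rangle$$
is analytic and bounded by $8$ on $\mathcal O$. By Lemma \ref{l:flux}, it is bounded by $8e^{-c_*\beta}$ on $[-2,-1]$. By the two constants theorem, it is bounded by $8e^{-\omega c_*\beta}$ on $[1/2,1]$, where $\omega>0$ is an absolute constant. It remains to take $\kappa<\min\{\kappa_0,\,1/2,\,\omega c_*/(K+2)\}$.
\end{proof}

\section{Quenched localization}\label{s:loc}
\subsection{A Wegner estimate}
\begin{proposition}\label{p:weg}
Let $D$ be a cube of radius $r\ge1$. Let $\Phi=\beta U+\Psi$, where $\beta\ge1$ and $\Psi$ is continuous and independent of $U$. For $N\ge1$, $E\in(0,1]$ and $0<\eps\le E/2$,
$$\Pp\big(\dist(E,\sigma(\cA_D))\le\eps,\ [\Phi]_D\le N\big)\le C(Nr/E)^C\eps.$$
\end{proposition}
\begin{proof}
In this proof $P$ stands for $C(Nr/E)^C$.

\emph{Step 1: every eigenvalue responds to some local perturbation.} Suppose that $[\Phi]_D\le N$, and let $f$ be a real normalized eigenfunction with eigenvalue $\lambda\in[E/2,2]$. Put
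$$F=(\lambda f^2-|\nabla f|^2)e^{-\Phi}.$$
By \eqref{e:schauder}, $f^2e^{-\Phi}\le P$ and $[F]_D\le P$. Testing the equation with $f\varphi$ gives, for Lipschitz $\varphi$,
\begin{equation}\label{e:F}
\int_D\varphi F\,dx=\int_Df\,\nabla f\cdot\nabla\varphi\,d\mu.
\end{equation}
Choose $\varphi=\frac12\log(1+f^2/a)$ with $a=1/(16\mu(D))$. Since $\osc_D\Phi\le P$, we have $0\le\varphi\le P$. Using the equation once more, now with the test function $\sqrt a\arctan(f/\sqrt a)$, we get
$$\int_D\varphi F\,dx=\lambda-\int_D\frac{a|\nabla f|^2}{a+f^2}\,d\mu=\lambda-\lambda\sqrt a\int_Df\arctan\frac f{\sqrt a}\,d\mu\ge\Big(1-\frac\pi8\Big)\lambda.$$
Hence $\sup_D|F|\ge1/P$.

Fix a smooth function $\phi$ with $\I_{Q_{1/2}}\le\phi\le\I_{Q_1}$. Consider the functions $\phi_j=\phi((\cdot-x_j)/\eta_1)$ with $x_j\in\eta_1\Z^d\cap D$. By the H\"older bound on $F$, we can take a non-random $\eta_1=1/P$ such that, for every eigenfunction as above,
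\begin{equation}\label{e:resp}
\Big|\int_D\phi_jF\,dx\Big|\ge1/P\quad\text{for some }j.
\end{equation}
There are at most $P$ functions $\phi_j$, and $\sup|\nabla\phi_j|+|\phi_j|_U\le P$.

\emph{Step 2: one-parameter families.} Fix $j$ and any continuous $\Phi$. Let $\lambda_1(s)\le\lambda_2(s)\le\cdots$ be the eigenvalues for the potential $\Phi+s\phi_j$, and put $\Lambda_k=\lambda_1+\dots+\lambda_k$. Multiplication by $e^{s\phi_j/2}$ is unitary between the two weighted spaces. So Ky Fan's principle gives
$$\Lambda_k(s)=\min\sum_{i=1}^k\Big\|\nabla f_i+\frac s2f_i\nabla\phi_j\Big\|_D^2,$$
the minimum being over orthonormal families in $L^2(D,\mu)$. In particular $\Lambda_k(s)-k\sup|\nabla\phi_j|^2s^2$ is concave. Thus all the $\Lambda_k$ are differentiable outside a countable set.

Suppose they are differentiable at $s$, which we may take to be $0$ by changing $\Phi$. Let $f$ be any real normalized eigenfunction, with eigenvalue $\lambda$, and let $k$ be the first index with $\lambda_k=\lambda$. The first $k-1$ eigenfunctions form a minimizing family, and so do they together with $f$. The corresponding quadratic polynomials touch $\Lambda_{k-1}$ and $\Lambda_k$ from above. By \eqref{e:F},
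\begin{equation}\label{e:HF}
\lambda_k'=\Lambda_k'-\Lambda_{k-1}'=\int_D\phi_jF\,dx.
\end{equation}

Now suppose that $\lambda_k(s_0)\le2$ and $k\le P$. By min-max, $\lambda_k(s)\le2e^2$ for $|s-s_0|\le2$. The concavity above then shows that the supremum and the total variation of $\lambda_k'$ on $[s_0-1,s_0+1]$ are at most $P$. Let $R(y)=\max\{-\eps,\min\{\eps,y-E\}\}$. Integration by parts yields
\begin{equation}\label{e:BV}
\int_{s_0-1}^{s_0+1}\I_{\{|\lambda_k-E|\le\eps\}}(\lambda_k')^2\,ds=\int_{s_0-1}^{s_0+1}(R\circ\lambda_k)'\,\lambda_k'\,ds\le P\eps.
\end{equation}

\emph{Step 3: averaging.} For each $j$, use \eqref{e:bump} to write $\Phi=\Phi_j+\xi_j\phi_j$. Here $\xi_j$ is independent of $\Phi_j$ and has density at most $P$. Almost surely, for every $j$, the value $\xi_j$ is a point of differentiability for the family $\Phi_j+s\phi_j$. By Lemma \ref{l:cell}(a), \eqref{e:resp} and \eqref{e:HF}, on the event in the proposition there are $j$ and $k\le P$ such that
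$$|\lambda_k(\xi_j)-E|\le\eps\qquad\text{and}\qquad|\lambda_k'(\xi_j)|\ge1/P.$$
Given $\Phi_j$, the condition $[\Phi]_D\le N$ confines $\xi_j$ to an interval of length at most $P$. By \eqref{e:BV}, the part of this interval where the last display holds has measure at most $P\eps$. Summing over $j$ and $k$ completes the proof.
\end{proof}

\subsection{Multiscale analysis}
We need a version of the geometric resolvent inequality.

\begin{lemma}\label{l:gri}
Let $D=Q_r(z)$ with $r\ge2$, let $\Sigma=D\setminus Q_{r-1}(z)$, and let $F\subset Q_{r-1}(z)$. If $E\in[0,1]\setminus\sigma(\cA_D)$ and $f$ is a solution at energy $E$ in $D$, then
$$\|f\|_F\le C\big\|\I_\Sigma(\cA_D-E)^{-1}\I_F\big\|\,\|f\|_\Sigma.$$
\end{lemma}
\begin{proof}
Let $a$ vanish outside $F$, and put $u=(\cA_D-E)^{-1}a$. Take a cutoff $\chi$ equal to $1$ on $Q_{r-2/3}(z)$ and to $0$ outside $Q_{r-1/3}(z)$, with $|\nabla\chi|\le C$. Testing the equation of $u$ with $\chi f$ and that of $f$ with $\chi u$ gives
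$$\int fa\,d\mu=\int\nabla\chi\cdot(f\nabla u-u\nabla f)\,d\mu.$$
Both $f$ and $u$ solve $\cA w=Ew$ in $\Sigma$. By \eqref{e:cac}, the right side is at most $C\|f\|_\Sigma\|u\|_\Sigma$.
\end{proof}

Define lengths by
$$\ell_0=1,\qquad\ell_1=3,\qquad\ell_{k+2}=n_k\ell_{k+1},\qquad n_k=100\cdot2^k.$$
For a constant $K_1\ge2$ to be fixed below, put $\gamma_0=2K_1+2$ and
$$\gamma_{k+1}=\Big(1-\frac{19}{n_k}\Big)\Big(\gamma_k-\frac{2K_1(k+1)^2}{\ell_{k+1}}\Big).$$
Since $\prod_k(1-19/n_k)>0.6$ and $\sum_k(k+1)^2/\ell_{k+1}<1/2$, we have $\gamma_k\ge1$ for all $k$.

Write $A=\kappa\beta$ and $I_\beta=[e^{-A}/2,e^{-A}]$. Call $z\in\ell_k\Z^d$ \emph{$(k,E)$-regular} if every solution $f$ at energy $E$ in $Q_{\ell_{k+1}}(z)$ satisfies
$$\|f\|_{Q_{\ell_k}(z)}\le e^{-\gamma_kA\ell_{k+1}}\|f\|_{Q_{\ell_{k+1}}(z)},$$
and \emph{$(k,E)$-singular} otherwise. This depends only on $\Phi$ in $Q_{\ell_{k+1}}(z)$. The events below are projections of Borel sets, so they are measurable in the completed probability space.

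\begin{proposition}\label{p:msa}
There are constants $K_1,\delta,M,\beta_0$ and $\kappa\in(0,1/2)$ such that the following holds for all $\beta\ge\beta_0$ and $k\ge0$. Let $z,z'\in\ell_k\Z^d$ with $|z-z'|_\infty\ge3\ell_{k+1}$. Let $h$ be a non-random $C^1$ function with $|\nabla h|\le M2^{-k}$ on $Q_{\ell_{k+1}}(z)\cup Q_{\ell_{k+1}}(z')$. Then, for $\Phi=\beta(W_{0,\ell_k}+h)$,
$$\Pp\big(\text{for some $E\in I_\beta$, both $z$ and $z'$ are $(k,E)$-singular}\big)\le p_k:=\delta\,2^{-20dk}.$$
\end{proposition}
\begin{proof}
The constants are chosen in the order $K_1,\delta,M,\kappa,\beta_0$. The case $k=0$ follows from Lemma \ref{l:gri} and Proposition \ref{p:init} with $K=3\gamma_0+1$; this determines $\kappa$.

Assume the statement for $k$, and let $z,z',h$ be as in the statement for $k+1$. Call $Q_{\ell_{k+2}}(z)$ and $Q_{\ell_{k+2}}(z')$ the large cubes. We have $\Phi=\beta(W_{0,\ell_k}+h')$ with $h'=W_{\ell_k,\ell_{k+1}}+h$. We exclude three events.

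\emph{(1) The bound $|\nabla h'|\le M2^{-k}$ fails somewhere on the large cubes.} We have $\ell_{k+2}/\ell_k\le C4^k$ and $\ell_k^{1-H}\ge c4^k$. By \eqref{e:grad}, this event has probability at most $C4^{dk}\exp(-cM^24^k)$. For $M$ large, this is at most $p_{k+1}/4$ for all $k$.

\emph{(2) Event (1) does not occur, and for some $E\in I_\beta$ a large cube contains four cubes $Q_{\ell_{k+1}}(y_i)$ whose centers are $(k,E)$-singular and at mutual distance at least $3\ell_{k+1}$.} Condition on $h'$ and split the four centers into two pairs. The events for the two pairs are independent, and each has probability at most $p_k$. So this event has probability at most $C4^{4dk}p_k^2$, which is at most $p_{k+1}/4$ for small $\delta$.

\emph{(3) For some $1\le j,j'\le n_k$, some $E\in I_\beta$ is within $\eps_k$ of the spectra of both $\cA_{Q_{j\ell_{k+1}}(z)}$ and $\cA_{Q_{j'\ell_{k+1}}(z')}$.} Here
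$$N_k=e^{(k+1)^2A},\qquad\eps_k=N_k^{-K_1}.$$
Note that $\ell_{k+2}\le C^{(k+1)^2}$. By \eqref{e:grad} and Markov's inequality, the H\"older seminorm of $\Phi$ exceeds $N_k$ on one of the large cubes with probability at most $C\beta M\ell_{k+2}/N_k$. The potentials on the two large cubes are independent. Condition on the first, and apply Proposition \ref{p:weg} on the second, at each of the relevant eigenvalues of the first. Their number is bounded by Lemma \ref{l:cell}(a). For large $\beta$, the probability of (3) is therefore at most
$$C\beta M\ell_{k+2}/N_k+N_k^{C'}\eps_k,$$
where $C'\ge1$ depends only on $d$ and $H$. Fix $K_1=C'+1$. For large $\beta$, the bound is at most $p_{k+1}/4$ for all $k$.

Suppose that none of these events occurs, and let $E\in I_\beta$. By (3), for one of the two centers, say $z$, we have $\dist(E,\sigma(\cA_{Q_{j\ell_{k+1}}(z)}))>\eps_k$ for all $j\le n_k$. Let $f$ be a solution in $Q_{\ell_{k+2}}(z)$, and put $a_j=\|f\|_{Q_{j\ell_{k+1}}(z)}$. By (2), the singular centers in $Q_{(n_k-1)\ell_{k+1}}(z)$ lie at distance less than $3\ell_{k+1}$ from one of at most three points. So, for all but at most $18$ values of $j\in\{1,\dots,n_k-1\}$, every point of $\ell_k\Z^d\cap\partial Q_{j\ell_{k+1}}(z)$ is $(k,E)$-regular.

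For such $j$, the cubes of radius $\ell_k$ around these points cover the shell $\Sigma$ of $Q_{j\ell_{k+1}}(z)$. The concentric cubes of radius $\ell_{k+1}$ lie in $Q_{(j+1)\ell_{k+1}}(z)$. By Lemma \ref{l:gri},
$$a_j\le C\eps_k^{-1}\|f\|_\Sigma\le C\eps_k^{-1}\ell_{k+2}^d\,e^{-\gamma_kA\ell_{k+1}}a_{j+1}\le N_k^{2K_1}e^{-\gamma_kA\ell_{k+1}}a_{j+1}.$$
For the other values of $j$ we use $a_j\le a_{j+1}$. Multiplying these inequalities gives $a_1\le e^{-\gamma_{k+1}A\ell_{k+2}}a_{n_k}$. Thus $z$ is $(k+1,E)$-regular, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loc}]
Fix $\beta\ge\beta_0$ and let $\Phi=\beta W$.

\emph{Step 1: decay of solutions.} By \eqref{e:grad}, the probability that $|\nabla W_{\ell_k,\infty}|>M2^{-k}$ somewhere in $Q_{20\ell_{k+2}}$ is summable in $k$. Condition on $W_{\ell_k,\infty}$, and apply Proposition \ref{p:msa} to the at most $C4^{dk}$ pairs $(0,z)$ below. By the Borel--Cantelli lemma, almost surely the following holds for all large $k$ and all $E\in I_\beta$. Either $0$ is $(k,E)$-regular, or all $z\in\ell_k\Z^d$ with $3\ell_{k+1}\le|z|_\infty\le12\ell_{k+2}$ are.

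Let $f\ne0$ be a solution on $\R^d$ at an energy $E\in I_\beta$, with $\|f\|_{Q_R}=O(R^d)$. If $0$ were $(k,E)$-regular for infinitely many $k$, then $f$ would vanish. So the second alternative holds for all large $k$. Put $a(z)=\|f\|_{Q_{\ell_k}(z)}$. At a regular point, for large $k$,
$$a(z)\le e^{-3A\ell_{k+1}/4}\max\{a(z'):z'\in\ell_k\Z^d,\ |z'-z|_\infty\le\ell_{k+1}\}.$$
If $6\ell_{k+1}\le|z|_\infty\le8\ell_{k+2}$, we can iterate this $\lfloor|z|_\infty/(2\ell_{k+1})\rfloor\ge|z|_\infty/(3\ell_{k+1})$ times. We obtain $a(z)=O(|z|^de^{-A|z|_\infty/4})$, and hence $\|f\|_{Q_1(x)}\le e^{-A|x|_\infty/5}$ for all large $x$. Almost surely $W(x)=o(|x|)$ and $[W]_{Q_1(x)}=O(|x|)$. So \eqref{e:schauder} gives
\begin{equation}\label{e:decay}
\limsup_{|x|\to\infty}\frac{\log|f(x)|}{|x|_\infty}\le-\frac{\kappa\beta}5.
\end{equation}
By \eqref{e:cac}, $f$ also belongs to the form domain, so it is an eigenfunction of $\cA$.

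\emph{Step 2: pure point spectrum.} We recall the usual construction of generalized eigenfunctions. Let $w(x)=(1+|x|)^{-d}$. By \eqref{e:diag} and stationarity of the increments, $\int w(x)^2q_1(x,x)\,\mu(dx)$ has finite expectation. Thus, almost surely, $\nu(J)=\|w\I_J(\cA)\|_{HS}^2$ defines a locally finite measure on $\R$.

Let $\varphi\in L^2(\mu)$ have compact support and spectral measure $\nu_\varphi$. Put $J_\eps=[E-\eps,E+\eps]$. For $\nu_\varphi$-almost every $E$, the ratio $\nu(J_\eps)/\nu_\varphi(J_\eps)$ stays bounded as $\eps\downarrow0$. The functions $f_\eps=\I_{J_\eps}(\cA)\varphi/\nu_\varphi(J_\eps)$ satisfy $\langle f_\eps,\varphi\rangle=1$ and
$$\|wf_\eps\|^2\le\frac{\nu(J_\eps)}{\nu_\varphi(J_\eps)},\qquad\|w(\cA-E)f_\eps\|^2\le\eps^2\frac{\nu(J_\eps)}{\nu_\varphi(J_\eps)}.$$
As in \eqref{e:cac}, their gradients are locally bounded in $L^2$. A weak limit is a nonzero solution $f$ with $wf\in L^2(\mu)$. By Step 1, $\nu_\varphi$-almost every $E\in I_\beta$ is therefore an eigenvalue. Since eigenvalues are countable and such $\varphi$ are dense, the spectrum of $\cA$ in $I_\beta$ is pure point.

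\emph{Step 3: conclusion.} Undo the scaling. Almost surely, $-L$ has pure point spectrum in $\frac12\beta^{-2/H}I_\beta$. Since $\kappa<1/2$, these intervals, for large integers $\beta$, cover an interval $(0,\lambda_0]$. If $\lambda$ belongs to one of them, then $\beta\le|\log\lambda|/\kappa$. The rate in \eqref{e:decay} becomes $\kappa\beta^{1-1/H}/5\ge c_0\sqrt d\,|\log\lambda|^{1-1/H}$, which proves (ii). Theorem \ref{t:ann} gives $\mathcal N(0)=0$, so by stationarity $0$ is almost surely not an eigenvalue.

It remains to identify the spectrum. The increments of $W$ are ergodic under translations, and $\Pp(\osc_{Q_R}W\le1/R)>0$. So almost surely, for every integer $R$, there is a cube $Q_R(z)$ on which $W$ oscillates by at most $1/R$. Take $E>0$ and $f=\chi((x-z)/R)\cos(\sqrt Ex_1)$, where $0\ne\chi\in C_c^\infty(Q_1)$. With $\Phi=W$, we have for all test functions $\varphi$ and large $R$
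$$\Big|\int(\nabla f\cdot\nabla\varphi-Ef\varphi)\,d\mu\Big|\le\frac{C(E,\chi)}R\,\|f\|\,\big(\|\nabla\varphi\|+\|\varphi\|\big).$$
Hence $E\in\sigma(-2L)$, by the form version of Weyl's criterion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:exp}]
Write $p^X(t,x,y)=\langle p^X(1/2,x,\cdot),e^{(t-1)L}p^X(1/2,y,\cdot)\rangle$, and split the spectrum at $\lambda_0$. Theorem \ref{t:loc} identifies the lower part with the sum. The Cauchy--Schwarz inequality bounds the upper part.
\end{proof}

\section{Annealed heat kernel asymptotics for large times}\label{s:ann}
Put $\beta=\log t$, $T=e^\beta\beta^{-2/H}$ and $\Phi=\beta W$. By scaling and stationarity of the increments, for every $x$,
\begin{equation}\label{e:trace}
(\log t)^{d/H}\,\Ee[p(t,x,x)]=\Ee\int_{[0,1]^d}q_T(y,y)\,\mu(dy).
\end{equation}
Let $\mathcal Z_a=\{m:\mathsf D(m)\ge a\}$. We shall show that the integral counts the points of $\mathcal Z_1$.

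\begin{proposition}\label{p:count}
As $\beta\to\infty$, almost surely and in $L^1$,
$$\int_{[0,1]^d}q_T(y,y)\,\mu(dy)\longrightarrow\#\big(\mathcal Z_1\cap[0,1]^d\big).$$
\end{proposition}

We begin with two lemmas.

\begin{lemma}\label{l:generic}
We have $0<\theta<\infty$, and the following hold almost surely.
\begin{itemize}
\item[(i)] No point has depth exactly $1$, and no point of $\mathcal Z_1$ lies on the boundary of a dyadic cube.
\item[(ii)] If $\mathsf D(m)>1$, there is $a>1$ such that the component $O$ of $m$ in $\{W<W(m)+a\}$ is bounded, and $m$ is the only minimizer of $W$ on $\overline O$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{e:bump}, the minima of $W$ on two disjoint closed rational cubes are almost surely different. So distinct local minima have distinct values. If $W$ oscillates by less than $a$ on a cube, every point of $\mathcal Z_a$ in that cube minimizes $W$ on it; hence there is at most one. This gives
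$$\#(\mathcal Z_a\cap[0,1]^d)\le C(1+[W]_{Q_1}/a)^{d/\alpha},$$
so $\theta<\infty$. By stationarity and scaling, $\mathcal Z_a$ has intensity measure $\theta a^{-d/H}dx$, which implies (i). With positive probability $\min_{Q_1}W<\min_{\partial Q_1}W$, because $C_c^\infty(\R^d)$ lies in the Cameron--Martin space of $U$. On that event some point has positive depth, so $\theta>0$.

For (ii), fix a rational point $m'$ and rationals $a',a''>0$. Consider the event that the component of $m'$ in $\{W<W(m')+a'\}$ is unbounded and does not meet $\{W<W(m')-a''\}$. Lemma \ref{l:shallow}, applied to $R^{-H}W(m'+R\,\cdot)$ with $J=1$, bounds its probability by $C(a'+a'')R^{-H}$ for every $R$. So it is a null event. Given $m$ with $\mathsf D(m)>1$, choose $m'$ close to $m$, and choose $a'$ so that $a:=W(m')+a'-W(m)\in(1,\mathsf D(m))$. Then $W\ge W(m)$ on $O$, so $O$ is bounded. A second minimizer would be another local minimum with the same value.
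\end{proof}

For a cube $B$, put
$$\pi_B=\frac1{\mu(B)}\int_BS_T\I_B\,d\mu\in[0,1].$$

\begin{lemma}\label{l:level}
Let $B\subset[0,1]^d$ be a cube with $\osc_BW\le1/4$. With $N=\beta(1+[W]_{Q_3})$ and $\beta$ large,
$$\Big|\int_Bq_T(y,y)\,\mu(dy)-\pi_B\Big|\le Pe^{-\beta/4}.$$
\end{lemma}
\begin{proof}
Fix $z\in B$ and let $f=q_T(z,\cdot)$. By the spectral theorem,
$$\|\nabla f\|_{\R^d}^2\le\frac CTq_1(z,z),\qquad|\cA f(y)|\le\frac CT\sqrt{q_1(z,z)\,q_1(y,y)}.$$
Use \eqref{e:diag} to bound $q_1$. For $y\in B$, the estimate \eqref{e:moser} with $a=\bar f(y)$ and the Poincar\'e inequality give
$$|f(y)-\bar f(y)|\le PT^{-1/2}e^{\beta\max_BW}.$$
By Lemma \ref{l:cell}(c), the same bound holds for $\osc_B\bar f$, and hence for $\osc_Bf$. In particular it bounds the difference between $q_T(z,z)$ and the $\mu$-average of $f$ over $B$. Integrate over $z\in B$, using $\mu(B)\le e^{-\beta\min_BW}$ and $T^{-1/2}=\beta^{1/H}e^{-\beta/2}$.
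\end{proof}

\begin{proof}[Proof of Proposition \ref{p:count}]
Divide $[0,1]^d$ into at most $C(1+[W]_{Q_3})^{d/\alpha}$ closed dyadic cubes $B$ with $\osc_BW\le1/4$. This partition does not depend on $\beta$. By Lemma \ref{l:level}, the integral equals $\sum_B\pi_B+o(1)$, and it is bounded by $C(1+[W]_{Q_3})^C$ uniformly in large $\beta$. This bound is integrable, so it suffices to prove almost sure convergence.

Fix $W$ as in Lemma \ref{l:generic}. Fix a cube $B$ and a minimizer $m$ of $W$ on $B$. Then $\mu(B)=e^{-\beta W(m)+o(\beta)}$.

\emph{Case $\mathsf D(m)>1$.} Take $a$ and $O$ from Lemma \ref{l:generic}(ii), and let $1<a_1<a$. Then $B\subset O$, and $m$ is interior to $B$. Choose a Lipschitz function $0\le\chi\le1$, independent of $\beta$, which vanishes outside $O$ and equals $1$ on $O\cap\{W\le W(m)+a_1\}$. The minimum of $W$ on $\overline O\setminus\operatorname{int}B$ exceeds $W(m)$, and $a_1>1$. Therefore
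$$\|\chi-\I_B\|^2=o(\mu(B)),\qquad T\|\nabla\chi\|^2=o(\mu(B)).$$
Since $\langle\chi,S_T\chi\rangle\ge\|\chi\|^2-\frac T2\|\nabla\chi\|^2$, we get $\pi_B\to1$.

\emph{Case $\mathsf D(m)<1$.} There are $a<1$ and a point $y$ with $W(y)<W(m)$ such that every $x\in B$ is joined to $y$ by a curve in $\{W\le W(m)+a\}$. These curves can be taken inside one large cube, on which we apply Lemma \ref{l:cell}; here $P$ is polynomial in $\beta$. The function $u=S_T\I_B$ satisfies
$$\|u\|^2\le\mu(B)\le e^{-\beta W(m)},\qquad\|\nabla u\|^2\le\mu(B)/T.$$
By parts (b) and (c) of that lemma, uniformly in $x\in B$,
$$\bar u(x)\le Pe^{\beta(W(y)-W(m))/2}+Pe^{\beta a/2}T^{-1/2}\longrightarrow0.$$
By part (a), $\mu(B)^{-1}\int_B|u-\bar u|\,d\mu\le T^{-1/2}$. Hence $\pi_B\to0$.

By Lemma \ref{l:generic}, the cubes of the first case correspond bijectively to the points of $\mathcal Z_1\cap[0,1]^d$. This proves the proposition.
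\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ann}]
Lemma \ref{l:generic} gives $0<\theta<\infty$. The first limit follows from \eqref{e:trace} and Proposition \ref{p:count}. Since
$$\Ee[p(t,0,0)]=\int_{[0,\infty)}e^{-\lambda t}\,d\mathcal N(\lambda)$$
and $(\log t)^{-d/H}$ is slowly varying, Karamata's Tauberian theorem gives the second.
\end{proof}

\end{document}
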